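\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}

\title[$S^1$-localisation and a second closed characteristic]{$S^1$-localisation in positive characteristic, and a second closed characteristic on degenerate star-shaped hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is a long-standing conjecture that every star-shaped hypersurface in $\bR^{2n}$, $n\ge 2$, carries at least two closed characteristics. We prove this in every dimension, with no convexity, index or nondegeneracy hypothesis, provided that the linearised return map has no eigenvalue which is a root of unity other than $1$. The eigenvalue $1$ may have any multiplicity. We also treat the case of one resonant pair of eigenvalues, completely when $n$ is even and up to one explicit family when $n$ is odd. The proofs apply $S^1$-localisation with $\bF_p$-coefficients to the action functional. This splits the resonance identity of Viterbo and Liu--Long--Wang into two integrality statements, one for each parity.
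\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $Y\subset\bR^{2n}$, with $n\ge2$, be a smooth compact star-shaped hypersurface. Rabinowitz \cite{rabinowitz} showed that $Y$ carries a closed characteristic, and the multiplicity conjecture predicts that there are at least $n$ geometrically distinct ones. For convex $Y$, Long--Zhu \cite{longzhu} found $\lfloor n/2\rfloor+1$ of them, and \c{C}ineli--Ginzburg--G\"urel \cite{cgg} proved the conjecture for all dynamically convex $Y$.

Without a convexity assumption, even the existence of a second closed characteristic is open for $n\ge3$. For $n=2$ it is due to Cristofaro-Gardiner--Hutchings \cite{cgh} and Ginzburg--Hein--Hryniewicz--Macarini \cite{ghhm}, with another proof by Liu--Long \cite{liulong}. In higher dimensions it was proved by Hu--Long \cite{hulong} when all iterates of all closed characteristics are nondegenerate, meaning that no eigenvalue of a linearised return map is a root of unity. See \cite{agkm} for other contact manifolds, and \cite{fanzhao} for larger lower bounds under a hypothesis on the mean indices. These works also assume nondegeneracy.

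The difficulty with a degenerate orbit is that its local cohomology may be arbitrarily large, in both even and odd degrees. The resonance identity of Viterbo \cite{viterbo89} and Liu--Long--Wang \cite{llw} only constrains the Euler characteristic of this cohomology. In this paper we constrain its total dimension. To do so we use $S^1$-equivariant cohomology with coefficients in $\bF_p$, which localises to the fixed-point set of $\bZ/p\subset S^1$. In a loop space, this fixed-point set is another copy of the loop space.

The resulting Smith inequality is a familiar tool, whose Floer-theoretic form is due to Seidel \cite{seidel} and Shelukhin--Zhao \cite{shelukhinzhao}. Shelukhin \cite{shelukhin} used it to produce periodic points. We borrow from \cite{cgg} the idea of combining it with an upper bound, so as to find long intervals of actions on which the dimension of filtered symplectic cohomology is constant. What we add is that on these intervals the equivariant cohomology is a free module, which lets us count the classes of each parity without any index hypothesis.

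\subsection{Main results}

Throughout, $x$ denotes a prime closed characteristic of $Y$, with linearised return map $P\in\mathrm{Sp}(2n-2)$ and mean index $\Delta$. We call $x$ \emph{resonant} if some eigenvalue of $P$ is a root of unity other than $1$.

In Section \ref{subsec:statement1} we prove the following.

\begin{theorem*}[\ref{theorem:nonresonant}]
If $x$ is the only prime closed characteristic of $Y$, then $x$ is resonant and $0<\Delta<2$.
\end{theorem*}

Thus $Y$ has two closed characteristics as soon as it has a non-resonant one, however degenerate. For example, this applies when $P$ is unipotent.

In Section \ref{subsec:statement2} we allow one resonant pair of eigenvalues.

\begin{theorem*}[\ref{theorem:onepair}]
Suppose that $x$ is the only prime closed characteristic of $Y$, and that the eigenvalues of $P$ which are roots of unity have total algebraic multiplicity at most $2$. Then $n$ is odd, these eigenvalues have odd order $q\ge3$, and $\Delta=1/q$.
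\end{theorem*}

Hence, when $n$ is even, a counterexample to the existence of two closed characteristics must have at least four eigenvalues that are roots of unity. For $n=2$ this recovers the known theorem in $\bR^4$.

Both results rest on the following statement from Section \ref{subsec:unsigned}. Let $l_m^+$ and $l_m^-$ be the dimensions of the rational equivariant local cohomology of $x^m$, in degrees congruent to $n+1$ and to $n$ modulo $2$ respectively. These sequences are periodic, and we write $\bar l^{\pm}$ for their averages.

\begin{theorem*}[\ref{theorem:unsigned}]
If $x$ is the only prime closed characteristic of $Y$, then $D^{\pm}=2\bar l^{\pm}/\Delta$ are integers, $D^+-D^-=1$, and $l_m^{\pm}\le D^{\pm}$ for every $m$.
\end{theorem*}

Here the equation $D^+-D^-=1$ is the known resonance identity. The full statement also identifies $D^++D^-$ with the largest dimension of the filtered cohomology of the action functional.

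\begin{remark}
We do not prove that a second closed characteristic always exists. Our theorems leave open the family in Theorem \ref{theorem:onepair}, and the resonant orbits with at least four eigenvalues that are roots of unity. See Remark \ref{remark:limits}.
\end{remark}

\section{Preliminaries}

\subsection{Closed characteristics and their indices}

Identify $\bR^{2n}$ with $\bC^n$, and let $J$ be multiplication by $\sqrt{-1}$. That $Y$ is star-shaped means that $Y=\rho^{-1}(1)$, where $\rho$ is positively homogeneous of degree $2$, and is smooth and positive away from the origin. Closed characteristics are the periodic orbits on $Y$ of $\dot z=J\nabla\rho(z)$. Since we may rescale $Y$, the normalisation in the next assumption is harmless.

\begin{assumption}
\label{assumption:one}
For the rest of the paper, $Y$ has exactly one prime closed characteristic $x$, and its period is $1$.
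\end{assumption}

Let $\nu_m=\dim\ker(P^m-1)$. Let $i_m$ be the Conley--Zehnder index of $x^m$, extended lower semicontinuously to degenerate orbits, and normalised so that the shortest orbit of an irrational ellipsoid has index $n+1$. The mean index is $\Delta=\lim i_m/m$, and we recall from \cite{long} that
\begin{equation}
\label{equation:index}
m\Delta-(n-1)\le i_m\le i_m+\nu_m\le m\Delta+(n-1).
\end{equation}
Let $N$ be the least even positive integer such that $\lambda^N=1$ for every eigenvalue $\lambda$ of $P$ that is a root of unity. Then $\nu_m=\nu_{\gcd(m,N)}$.

\subsection{A finite-dimensional model}
\label{subsec:model}

We work with a finite-dimensional reduction of the action functional, so that the circle acts on an honest space. The material in this subsection and the next is standard, compare \cite{amannzehnder, conleyzehnder, viterbo89, llw}. We include the arguments because we need arbitrary coefficient fields.

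\begin{definition}
Let $t\in\bR_{>0}\setminus\bZ$. A Hamiltonian $H=h\circ\rho$ is \emph{admissible of slope $t$} if $h$ is smooth and convex, $h=0$ near $0$, $h'=t$ near infinity, and $h''>0$ wherever $h'$ is a positive integer.
\end{definition}

For comparison we also use the Hamiltonians $Q_s(z)=\pi s|z|^2$ with $s\in\bR_{>0}\setminus\bZ$. For $H$ of either kind, consider
$$\cA_H(z)=\int_0^1\Bigl(\tfrac12\langle -J\dot z,z\rangle-H(z)\Bigr)$$
on loops $z:\bR/\bZ\to\bC^n$. If $H$ is admissible of slope $t$, its critical points are some constant loops, of action $0$, and one circle for each positive integer $m<t$. That circle consists of the rotations of $\sqrt r\,x^m$, where $h'(r)=m$, and its action is $rh'(r)-h(r)$.

Let $\Lambda_K$ be the space of loops whose Fourier modes $k$ satisfy $|k|\le K$, where $2\pi K>\sup\|\nabla^2H\|$. The functional $\cA_H$ is uniformly convex in the modes $k>K$ and uniformly concave in the modes $k<-K$. So for each $v\in\Lambda_K$ it has a unique critical point $v+w(v)$ on $v+\Lambda_K^{\perp}$, and
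$$a_H(v):=\cA_H(v+w(v))=\min_{w^+}\max_{w^-}\cA_H(v+w^++w^-).$$
This is the reduction of Amann--Zehnder \cite{amannzehnder}. The function $a_H$ is smooth and $S^1$-invariant, its Hessian is bounded, and its critical points correspond to those of $\cA_H$. Since $t\notin\bZ$, the equation $-J\dot z=t\nabla\rho(z)$ has no nonzero $1$-periodic solution. By Arzel\`a--Ascoli, $\|{-J\dot z}-t\nabla\rho(z)\|_{L^2}$ is therefore at least a positive multiple of $\|z\|_{L^2}$. As $\nabla H-t\nabla\rho$ is bounded, we obtain
\begin{equation}
\label{equation:gradient}
|\nabla a_H(v)|\ge\epsilon|v|-\epsilon^{-1}
\end{equation}
for some $\epsilon>0$. The same holds for $Q_s$.

Fix a field $\bF$, and put $d_K=(2K+1)n$. For any $c>0$, define
$$V^*(H)=H^{*+d_K}(\Lambda_K,\{a_H\le-c\};\bF),\qquad E^*(H)=H_{S^1}^{*+d_K}(\Lambda_K,\{a_H\le-c\};\bF).$$
The second is a module over $H^*(BS^1)=\bF[u]$. By \eqref{equation:gradient}, these groups do not depend on $c$, and they are the ordinary and equivariant cohomologies of the Conley index of the set of bounded gradient trajectories.

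Neither do they depend on $K$. Indeed, write $\Lambda_{K'}=\Lambda_K\oplus\Lambda'$. After an equivariant translation in the fibres, the reduced function on $\Lambda_{K'}$ is $a_H(v)+g(v,y)$. Here $g(v,\cdot)$ is uniformly convex in the positive modes and uniformly concave in the negative ones, with critical point $0$, and $|\partial_vg|\le C|y|$. An estimate \eqref{equation:gradient} then holds uniformly along the linear homotopy from $g$ to $\pi\sum k|y_k|^2$. By equivariant continuation \cite{floer}, the Conley index changes only by suspension with a complex representation of real dimension $d_{K'}-d_K$. In each argument below we take one $K$ large enough for all the Hamiltonians involved.

If $H\le H'+C$ then $a_{H'}\le a_H+C$, so inclusion of sublevel sets gives \emph{restriction maps} $V(H')\to V(H)$ and $E(H')\to E(H)$, compatible with composition. In particular, for admissible $H$ the groups depend only on the slope $t$. We denote them by $V_t$ and $E_t$.

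For an integer $m\ge1$, let $C_m^*$ and $L_m^*$ be the ordinary and equivariant cohomologies of the Conley index of the critical circle of $x^m$, again with degrees shifted by $d_K$. By continuation, they are independent of $H$ and $K$.

\begin{lemma}
\label{lemma:filtration}
Over any field $\bF$, the following hold.
\begin{enumerate}
\item If $m$ is the only integer in $(t,t')$, there are long exact sequences
$$C_m^*\to V_{t'}^*\to V_t^*\to C_m^{*+1},\qquad L_m^*\to E_{t'}^*\to E_t^*\to L_m^{*+1}.$$
If $(t,t')$ contains no integer, the restriction maps are isomorphisms.
\item For $t<1$, the space $V_t$ is one-dimensional and $E_t$ is free of rank one, both generated in degree $n$.
\item Given $t$ and $d$, the maps $V_{t'}^d\to V_t^d$ and $E_{t'}^d\to E_t^d$ vanish for all large $t'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), fix $H$ of slope $t$ and write $a=a_H$. Choose $b$ greater than its critical values, and $R_0$ such that $|\nabla a|\ge1$ outside the ball of radius $R_0$. Choose $H'\ge H$ of slope $t'$, equal to $H$ on $\{\rho\le R\}$, by increasing the slope over $R\le\rho\le2R$. The Hessian of $H'$ can be bounded independently of $R$. For large $R$, the function $a'=a_{H'}$ equals $a$ on the ball of radius $R_0+b+3$, and its new critical value, if there is one, exceeds $b$.

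Consider gradient trajectories in the region where the function takes values in $[-1,b]$. Those that meet the open ball of radius $R_0+1$ stay in the ball of radius $R_0+b+3$, so their union $G$ is the same for $a$ and $a'$. Those that miss the closed ball of radius $R_0$ run from level $b$ to level $-1$. By Mayer--Vietoris, both pairs in the inclusion
$$(\{a\le b\},\{a\le-1\})\subset(\{a'\le b\},\{a'\le-1\})$$
have the ordinary and equivariant cohomology of $(G,G\cap a^{-1}(-1))$. Thus the inclusion induces isomorphisms. The required sequences are now those of the triple $(\Lambda_K,\{a'\le b\},\{a'\le-1\})$.

The reduction of $\cA_{Q_s}$ is the quadratic form $\pi\sum(k-s)|z_k|^2$. Hence $V(Q_s)$ is one-dimensional and $E(Q_s)$ is free of rank one, generated in degree $n+2n\lfloor s\rfloor$. For (3), choose $s$ so large that $Q_s\ge t\rho$ and $n+2n\lfloor s\rfloor>d$. If $t'\rho\ge Q_s$, the restriction maps factor through the groups of $Q_s$, which vanish in degree $d$. For (2), choose $s,t,s',t'<1$ with $Q_s\le t\rho\le Q_{s'}\le t'\rho$. Each composite of two consecutive restriction maps is an isomorphism, so all three maps are.
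\end{proof}

\subsection{Local cohomology}
\label{subsec:local}

The critical circle of $x^m$ has stabiliser $\bZ/m$, Morse index $i_m+d_K$ and nullity $\nu_m+1$, see \cite{conleyzehnder, long}. We apply the equivariant splitting lemma of Gromoll--Meyer \cite{gromollmeyer} on a slice. It writes $a_H$, up to a constant, as the sum of a nondegenerate quadratic form and an invariant function $f_m$ on a $\nu_m$-dimensional representation $U_m$, with an isolated critical point at $0$. Let $W_m$ be the negative eigenspace of the quadratic form, and let $Z_m$ be the Conley index of $f_m$. Then the Conley index of the circle is
\begin{equation}
\label{equation:localindex}
S^1_+\wedge_{\bZ/m}(S^{W_m}\wedge Z_m).
\end{equation}

Let $\ell_m(y)=\sum_d\dim L_m^d(\bQ)\,y^d$ and $l_m=\ell_m(1)$. We write $\ell_m=\ell_m^++\ell_m^-$, where $\ell_m^+$ consists of the terms with $d\equiv n+1 \pmod 2$, and $l_m^{\pm}=\ell_m^{\pm}(1)$.

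\begin{lemma}
\label{lemma:local}
There is a constant $B$ such that the following hold.
\begin{enumerate}
\item Over any field, $C_m$ has dimension at most $B$ and Euler characteristic $0$, and lies in degrees $[m\Delta-n+1,m\Delta+n]$. The module $L_m$ vanishes in degrees below $m\Delta-n+1$.
\item If $m$ is invertible in $\bF$, then $uL_m=0$ and $\dim C_m=2\dim L_m$, and $L_m$ vanishes in degrees above $m\Delta+n-1$.
\item The numbers $l_m^{\pm}$ depend only on $\gcd(m,N)$.
\item Let $p>B$ be prime. If $p\nmid m$, then $L_m(\bF_p)$ has Poincar\'e polynomial $\ell_m$. If $p\mid m$, then $L_m(\bF_p)$ has no $u$-torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma_m$ be the orientation character of $W_m$. By \eqref{equation:localindex} and the Thom isomorphism,
\begin{equation}
\label{equation:Lm}
L_m^*\cong\widetilde H^{*-i_m}_{\bZ/m}(Z_m;\bF\otimes\sigma_m).
\end{equation}
The group $C_m$ is computed by the Wang sequence of a generator of $\bZ/m$ acting on $\widetilde H^{*-i_m}(Z_m)\otimes\sigma_m$. The integral cohomology of $Z_m$ is finitely generated and lies in degrees $[0,\nu_m]$. Put $j=\gcd(m,N)$. By Lemma \ref{lemma:iteration}, we may take $Z_m=Z_j$, with $\bZ/m$ acting on $Z_m$ and $\sigma_m$ through $\bZ/j$. So only finitely many spaces $Z_m$ occur, and (1) follows from \eqref{equation:index}.

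If $m$ is invertible, \eqref{equation:Lm} is the invariant part of $\widetilde H^{*-i_m}(Z_m)\otimes\sigma_m$, and $u$ vanishes in $H^*(B\bZ/m)$. This gives (2). Since $m\equiv j\pmod2$, part (3) is contained in Lemma \ref{lemma:iteration}(3).

For (4), enlarge $B$ so that $p>N$ and no $Z_j$ has $p$-torsion in its cohomology. Taking $\bZ/j$-invariants then commutes with reduction modulo $p$, which proves the first claim. If $p\mid m$, the Sylow $p$-subgroup $\Gamma\subset\bZ/m$ acts trivially on $Z_m$ and $\sigma_m$. Hence $L_m$ is free over $H^*(B\Gamma;\bF_p)$, on which $u$ acts injectively.
\end{proof}

\subsection{Symplectically degenerate maxima}

We need one dynamical input, which goes back to ideas of Hingston \cite{hingston}.

\begin{theorem}[{\cite{ghhm}, \cite[Section 4]{ginzburggurel}}]
\label{theorem:sdm}
Suppose that an isolated prime closed characteristic on a star-shaped hypersurface in $\bR^{2n}$, $n\ge 2$, has mean index $\Delta\in2\bZ$, and that its rational equivariant local homology is nonzero in degree $\Delta+n-1$. Then there are infinitely many prime closed characteristics.
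\end{theorem}

Such an orbit is called a symplectically degenerate maximum. In \cite{ginzburggurel} the local homology is defined by Floer theory. Its non-equivariant version is dual to $C_1$, by Viterbo's isomorphism \cite{viterbo96} between filtered Floer homology and the homology of sublevel sets of a finite-dimensional reduction. For a prime orbit, in either theory, the non-equivariant group is the tensor product of the equivariant one with the homology of a circle. So the hypothesis on local homology says that $L_1^{\Delta+n-1}(\bQ)\ne0$.

\section{Localisation in characteristic \texorpdfstring{$p$}{p}}

In this section $p$ is an odd prime and the coefficients are $\bF_p$.

\subsection{Localisation for a pair}

Let $X$ be a pair consisting of a finite-dimensional $S^1$-representation and a regular sublevel set of an invariant function. Assume that $H^*(X)$ is finite-dimensional, so that $H^*_{S^1}(X)$ is a finitely generated $\bF_p[u]$-module.

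\begin{lemma}
\label{lemma:pair}
\leavevmode
\begin{enumerate}
\item There is a natural isomorphism
$$\bigl(u^{-1}H^*_{S^1}(X)\bigr)^{\oplus2}\cong\bigl(H^*(X^{\bZ/p})\otimes\bF_p[u^{\pm1}]\bigr)^{\oplus2}$$
of ungraded $\bF_p[u^{\pm1}]$-modules.
\item The quotient $H^*_{S^1}(X)/u$ embeds in $H^*(X)$. The rank of $H^*_{S^1}(X)$ is at most $\dim H^*(X)$. If they are equal, then $H^*_{S^1}(X)$ is free and $H^*(X)=H^*_{S^1}(X)/u$.
\end{enumerate}
\end{lemma}

\begin{proof}
The homotopy quotient by $\bZ/p$ is a circle bundle over the homotopy quotient by $S^1$. A generator $\vartheta\in H^1(B\bZ/p)$ restricts to a generator of the first cohomology of each fibre. By Leray--Hirsch,
$$H^*_{\bZ/p}(X)=H^*_{S^1}(X)\oplus\vartheta H^*_{S^1}(X).$$
By the localisation theorem for $\bZ/p$, see \cite[Section 4]{quillen}, the restriction of the left-hand side to $H^*(X^{\bZ/p})\otimes H^*(B\bZ/p)$ becomes an isomorphism once $u$ is inverted. This is (1).

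For (2), the Gysin sequence presents $H^*(X)$ as an extension of $\ker u$ by $\operatorname{coker}u$. So $\dim H^*(X)$ equals the rank of $H^*_{S^1}(X)$ plus twice the number of its cyclic torsion summands.
\end{proof}

\subsection{Localisation for the action functional}

\begin{proposition}
\label{proposition:localisation}
For every $t\in\bR_{>0}\setminus\bZ$,
$$\dim V_{t/p}=\operatorname{rank}E_t\le\dim V_t.$$
If equality holds, then $E_t$ is free and $V_t=E_t/uE_t$. Moreover, if $t<t'$ and $V_{t'/p}\to V_{t/p}$ is surjective, then so is $u^{-1}E_{t'}\to u^{-1}E_t$.
\end{proposition}

\begin{proof}
Let $H$ be admissible of slope $t$, so that $H/p$ is admissible of slope $t/p$. Take $K$ divisible by $p$. The loops fixed by $\bZ/p$ are the $p$-fold iterates $z^p$, and
\begin{equation}
\label{equation:iterate}
\cA_H(z^p)=p\,\cA_{H/p}(z).
\end{equation}
The map $v\mapsto w(v)$ is equivariant. So iteration identifies $\Lambda_{K/p}$ with the fixed-point set of $\bZ/p$ in $\Lambda_K$, and $a_H$ restricts there to $p\,a_{H/p}$. This is compatible with the restriction maps, and we apply Lemma \ref{lemma:pair}.
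\end{proof}

\section{Consequences for a single closed characteristic}

\subsection{The two parities}
\label{subsec:unsigned}

We first bound $V_t$ uniformly in $t$ and in the field.

\begin{lemma}
\label{lemma:window}
We have $\Delta>0$. Over any field, $V_t$ lies in degrees $[t\Delta-n,t\Delta+n]$, has Euler characteristic $(-1)^n$, and has dimension at most $B'=1+B(2n/\Delta+1)$.
\end{lemma}

\begin{proof}
We use Lemmas \ref{lemma:filtration} and \ref{lemma:local}(1). If $\Delta\le0$ then $C_m^{n+1}=0$ for all $m$. So $V_{t'}^n\to V_{1/2}^n=\bF$ is surjective for all $t'$, contradicting Lemma \ref{lemma:filtration}(3).

The space $V_t$ is built from $V_{1/2}$ and the $C_m$ with $m<t$. This gives the Euler characteristic and the upper bound on degrees. If $d<t\Delta-n$, then $C_m^{d+1}=0$ for all $m>t$. So $V^d_{t'}\to V_t^d$ is surjective for all $t'>t$, and hence $V_t^d=0$. Finally, only the $m$ with $t-2n/\Delta\le m<t$ contribute in the remaining degrees.
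\end{proof}

Let $v_t(y)$ be the Poincar\'e polynomial of $V_t(\bF_p)$, with $p$ understood. We write $v_t=v_t^++v_t^-$, where $v_t^+$ consists of the terms of degree $d\equiv n\pmod2$. The shift from our convention for $\ell_m^{\pm}$ matches the degree of the connecting maps.

\begin{theorem}
\label{theorem:unsigned}
The numbers $D^{\pm}=2\bar l^{\pm}/\Delta$ are integers, $D^+-D^-=1$, and $l_m^{\pm}\le D^{\pm}$ for all $m$. For every sufficiently large prime $p$, the following also hold.
\begin{enumerate}
\item The maximum over $t$ of $\dim V_t(\bF_p)$ is $D:=D^++D^-$.
\item There is a block $I_p$ of $p-1$ consecutive positive integers such that, for $m\in I_p$, we have $v^{\pm}_{m-1/2}(1)=D^{\pm}$ and
\begin{equation}
\label{equation:step}
v_{m+1/2}^{\pm}=v_{m-1/2}^{\pm}+(y-y^{-1})\,\ell_m^{\pm},\qquad y^{-1}\ell_m^{\pm}\le v_{m-1/2}^{\pm},
\end{equation}
the inequality being coefficientwise.
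\end{enumerate}
\end{theorem}

\begin{proof}
Let $p>B$ be an odd prime, and use $\bF_p$-coefficients. By Lemma \ref{lemma:window}, $\dim V_t$ attains a maximum $D_p\le B'$. It does so on a whole interval $(k,k+1)$, with $k\ge0$ an integer. For non-integral $t\in(pk,pk+p)$, Proposition \ref{proposition:localisation} gives
$$D_p=\operatorname{rank}E_t\le\dim V_t\le D_p.$$
Hence $E_t$ is free, with Poincar\'e series $v_t(y)/(1-y^2)$.

Let $I_p=\{pk+1,\dots,pk+p-1\}$. For $m\in I_p$ we have $uL_m=0$, so the map from $L_m$ to the free module $E_{m+1/2}$ vanishes. We obtain a short exact sequence
$$0\to E_{m+1/2}^*\to E_{m-1/2}^*\to L_m^{*+1}\to0.$$
Taking Poincar\'e series gives the equation in \eqref{equation:step}. The surjection factors through $E_{m-1/2}/uE_{m-1/2}=V_{m-1/2}$, which gives the inequality.

By \eqref{equation:step}, the integers $D_p^{\pm}=v_t^{\pm}(1)$ are constant for $t\in(pk,pk+p)$. Let $\Sigma_t^{\pm}$ be the derivative of $v_t^{\pm}$ at $y=1$, that is, the sum of the degrees of the basis elements of that parity. It increases by $2l_m^{\pm}$ as $t$ crosses $m\in I_p$. On the other hand, Lemma \ref{lemma:window} gives $|\Sigma_t^{\pm}-D_p^{\pm}t\Delta|\le nB'$. Comparing $t=pk+\frac12$ with $t=pk+p-\frac12$, we find
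$$\Bigl|(p-1)\Delta D_p^{\pm}-2\sum_{m\in I_p}l_m^{\pm}\Bigr|\le2nB'.$$
Since $l_m^{\pm}$ is periodic, $D_p^{\pm}\to2\bar l^{\pm}/\Delta$ as $p\to\infty$. The $D_p^{\pm}$ are integers, so $D_p^{\pm}=D^{\pm}$ for all large $p$. This proves integrality, (1) and (2).

The Euler characteristic of $V_t$ gives $D^+-D^-=1$. For $p>N$ the block $I_p$ meets every residue class modulo $N$, so \eqref{equation:step} gives $l_m^{\pm}\le D^{\pm}$ for all $m$.
\end{proof}

\subsection{A degree carried by one iterate}

The previous proof used the iterates of order prime to $p$, whose local cohomology is annihilated by $u$. We now use an iterate of order divisible by $p$, whose local cohomology has no $u$-torsion. This transfers information from high iterates to low ones.

\begin{proposition}
\label{proposition:lonely}
Fix $m_0\ge1$. Suppose that, for infinitely many primes $p$, there is an integer $d\equiv n+1\pmod2$ such that $|d-pm_0\Delta|\le n$ and $L_m^d(\bQ)=0$ for all $m\ne pm_0$. Then $L_m^{n+1}(\bQ)\ne0$ for some $m\le m_0$.
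\end{proposition}

\begin{proof}
Suppose not. Take such a prime with $p>\max(B,m_0,2)$ and $(p-1)\Delta>2n+1$, and use $\bF_p$-coefficients. Put $t_{\pm}=pm_0\pm\frac12$ and $t_0=pm_0-p+\frac12$. We make three observations.

First, $u^{-1}E_{t_+}\to u^{-1}E_{1/2}$ is surjective. Indeed, $L_m^{n+1}=0$ for $m\le m_0$, so the generator of $E^n_{1/(2p)}$ lifts to $E^n_{t_+/p}$. Forgetting equivariance, $V_{t_+/p}\to V_{1/(2p)}$ is surjective, and Proposition \ref{proposition:localisation} applies.

Second, $E_{t_+}^{d-1}=0$. We have $L_m^d=0$ for all $m>pm_0$: by hypothesis and Lemma \ref{lemma:local}(4) if $p\nmid m$, and because $m\Delta-n+1>d$ if $p\mid m$. Hence $E_{t'}^{d-1}\to E_{t_+}^{d-1}$ is surjective for all $t'>t_+$, and we use Lemma \ref{lemma:filtration}(3).

Third, $E_{t_-}^{d-1}\to(u^{-1}E_{t_-})^{d-1}$ is surjective. By Lemmas \ref{lemma:pair}(2) and \ref{lemma:window}, the module $E_{t_0}$ is generated in degrees at most $t_0\Delta+n<d-1$. So the claim holds with $t_0$ in place of $t_-$. The integers $m\in(t_0,t_-)$ are prime to $p$, and satisfy $uL_m=0$ and $L_m^d=0$. Thus $E_{t_-}\to E_{t_0}$ is surjective in degree $d-1$, and is an isomorphism once $u$ is inverted. The claim follows.

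Since $d-1\equiv n\pmod 2$, the first observation gives a class $\alpha\in(u^{-1}E_{t_+})^{d-1}$ with nonzero image in $u^{-1}E_{1/2}$. Its image in $u^{-1}E_{t_-}$ is therefore nonzero, and by the third observation it is represented by some $\beta\in E_{t_-}^{d-1}$. The image of $\beta$ in $L_{pm_0}^d$ vanishes once $u$ is inverted, so it vanishes by Lemma \ref{lemma:local}(4). By exactness, $\beta$ comes from $E_{t_+}^{d-1}$, which is zero. This is a contradiction.
\end{proof}

\section{Application to the second closed characteristic}

\subsection{Statement 1: the non-resonant case}
\label{subsec:statement1}

We write $\varphi$ for Euler's function.

\begin{theorem}
\label{theorem:nonresonant}
Under Assumption \ref{assumption:one}, the orbit $x$ is resonant. Moreover,
\begin{equation}
\label{equation:first}
D\ge2l_1+1,
\end{equation}
and $0<\Delta<2-\varphi(N)/N$.
\end{theorem}

\begin{proof}
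Put $\bar l=\bar l^++\bar l^-$. Theorem \ref{theorem:unsigned} gives $\Delta=2\bar l/D$ and $l_m\le D$, so $\Delta\le2$.

We claim that $L_1^{n+1}(\bQ)=0$. Otherwise $n+1\le\Delta+n-1$ by Lemma \ref{lemma:local}(2), so $\Delta=2$. Then $x$ is a symplectically degenerate maximum, and Theorem \ref{theorem:sdm} contradicts Assumption \ref{assumption:one}.

Now take a large prime $p$ and $\bF_p$-coefficients. By the claim, the generator of $E_{1/2}$ lifts to $E_{3/2}$. Hence $V_{3/2}\to V_{1/2}$ is surjective, and
$$D\ge\dim V_{3/2}=\dim C_1+1=2l_1+1.$$
This is \eqref{equation:first}. We have $l_m=l_1<D/2$ whenever $m$ is prime to $N$, and $l_m\le D$ in general. Averaging gives $\Delta=2\bar l/D<2-\varphi(N)/N$.

Finally, suppose that $x$ is not resonant, so that $N=2$ and $\nu_2=\nu_1$. By Lemma \ref{lemma:iteration}(3), either $l_2^{\pm}=l_1^{\pm}$ or $l_2=0$. In both cases $(D^+,D^-)$ is a positive multiple of $(l_1^+,l_1^-)$. Since $D^+-D^-=1$, the integer $l_1^+-l_1^-$ is positive, and
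$$D=\frac{l_1^++l_1^-}{l_1^+-l_1^-}\le l_1.$$
This contradicts \eqref{equation:first}.
\end{proof}

\subsection{Statement 2: one resonant pair}
\label{subsec:statement2}

\begin{theorem}
\label{theorem:onepair}
Under Assumption \ref{assumption:one}, suppose that the eigenvalues of $P$ which are roots of unity have total algebraic multiplicity at most $2$. Then $n$ is odd, these eigenvalues have odd order $q\ge3$, and $\Delta=1/q$.
\end{theorem}

\begin{proof}
By Theorem \ref{theorem:nonresonant}, the eigenvalues in question are a pair $\zeta,\zeta^{-1}$ of order $q\ge2$. Thus $\nu_m=0$ if $q\nmid m$, and $\nu_m=\nu_q$ if $q\mid m$.

\emph{Step 1: the local cohomology.} Call an integer $m$ \emph{ordinary} if $q\nmid m$, and either $m$ is odd or $i_2\equiv i_1\pmod2$. By Lemma \ref{lemma:iteration}, for positive ordinary $m$ we have $\ell_m=y^{i_m}$ with $i_m\equiv i_1\pmod2$, and $l_m=0$ for the other $m$ not divisible by $q$.

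By \eqref{equation:first} we have $D\ge3$, so both $D^+$ and $D^-$ are positive. Some multiple of $q$ must therefore have local cohomology of parity opposite to $i_1$. By Lemma \ref{lemma:iteration}(3), so does $q$ itself. By Lemma \ref{lemma:iteration}(4), the critical point of $f_q$ is then not a strict extremum. If $\nu_q$ were $1$, then $f_q$ would be an even function of one variable, whose isolated critical point is a strict extremum. So $\nu_q=2$. The Conley index of an isolated critical point in the plane that is not an extremum has cohomology only in degree $1$. Hence $\ell_q=ry^{i_q+1}$ with $r\ge1$.

Put $M=2q$ if $q$ is odd and $i_2\not\equiv i_1\pmod2$, and $M=q$ otherwise. Call $m>0$ \emph{special} if $m\equiv q\pmod M$. By Lemma \ref{lemma:iteration}(3), we have $\ell_m=ry^{i_m+1}$ for special $m$, in degree of parity opposite to $i_1$, and $l_m=0$ for the other multiples of $q$.

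Let $e$ be the number of ordinary residue classes modulo $M$. In some order, $D^+$ and $D^-$ are $2e/(M\Delta)$ and $2r/(M\Delta)$. As they differ by $1$, we get $M\Delta=2|e-r|\ge2$. Theorem \ref{theorem:unsigned} also gives $r\le2r/(M\Delta)$. Therefore
\begin{equation}
\label{equation:period}
M\Delta=2,\qquad\{D^+,D^-\}=\{e,r\}.
\end{equation}

\emph{Step 2: the degrees.} Let $\psi(s)=1-2(s-\lfloor s\rfloor)$ for $s\notin\bZ$, and $\psi(s)=0$ for $s\in\bZ$. Since $\nu_q=2$, the resonant block of $P$ is conjugate to a rotation. By the iteration formula for the index \cite[Chapter 8]{long}, there are a rational number $\theta_0$ of denominator $q$ and irrational numbers $\theta_1,\dots,\theta_k$ such that
$$\mu(m):=m\Delta+\sum_{j=0}^k\psi(m\theta_j)$$
equals $i_m$ for $m>0$ not divisible by $q$, and $i_m+1$ for $m>0$ divisible by $q$. Thus $\mu(m)$ is the degree of $L_m(\bQ)$ whenever this group is nonzero. The function $\mu:\bZ\to\bZ$ is odd.

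For any finite set $F\subset\bZ\setminus\{0\}$, the set of $\tau\in2q\bZ$ such that
\begin{equation}
\label{equation:recurrence}
\mu(m+\tau)=\mu(m)+\tau\Delta\quad\text{for all }m\in F
\end{equation}
has bounded gaps. Indeed, $\tau\Delta$ is an even integer by \eqref{equation:period}, so both sides are integers. They are close, and hence equal, whenever all the $\tau\theta_j$ are close enough to integers. A translation of a torus returns near the origin with bounded gaps. In particular, for large $p$ we may choose $\tau$ in the block $I_p$, as far from its ends as we wish.

On $I_p$, consider the part of $v_t$ that is changed by the special iterates. It has total dimension $r$. By \eqref{equation:step}, it equals $ry^{\mu(m)-1}$ just before a special $m$ and $ry^{\mu(m)+1}$ just after, and it is then unchanged until $m+M$. So $\mu(m+M)=\mu(m)+2$ when $m,m+M\in I_p$ are special. By \eqref{equation:recurrence}, this holds for every special $m$. Hence $\mu(m)-m\Delta$ is constant on the special integers. Its average is $0$, by equidistribution of each $m\theta_j$ with $j\ge1$. We conclude that
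\begin{equation}
\label{equation:special}
\mu(m)=m\Delta\quad\text{for all special }m.
\end{equation}

\emph{Step 3: the case $q\Delta\equiv n+1\pmod2$.} Here only the special iterates have local cohomology in degrees congruent to $n+1$, and by \eqref{equation:special} their degrees are distinct. For each odd prime $p$, the integer $pq$ is special. So Proposition \ref{proposition:lonely} applies, with $m_0=q$ and $d=pq\Delta$. It gives $L_m^{n+1}(\bQ)\ne0$ for some $m\le q$. This $m$ is special, so $m=q$ and $n+1=q\Delta\le2$. As $n\ge2$, this case cannot occur.

\emph{Step 4: the case $q\Delta\equiv n\pmod2$.} Now $D^+=e$ and $D^-=r$, so $e=r+1$. If $M=2q$, then $q$ is odd, $\Delta=1/q$ and $n$ is odd, as the theorem asserts. It remains to exclude $M=q$, in which case $q\Delta=2$ and $n$ is even.

Let $c_d=\sum_{m\ge1}\dim L_m^d(\bQ)$. The even degrees come from the special iterates, so $c_{-2}=c_0=0$ and $c_2=r$. For large $t$, both $E_t$ and $E_{1/2}$ vanish in degrees at most $1$, by Lemmas \ref{lemma:window} and \ref{lemma:filtration}(2). The exact sequences of Lemma \ref{lemma:filtration} therefore give the Morse inequalities $c_d\le c_{d-1}+c_{d+1}$ for $d\le1$. Hence
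\begin{equation}
\label{equation:morse}
c_{-1}=0,\qquad c_1\le r.
\end{equation}

On the other hand, let $t_1$ and $t_2$ be the half-integers just before and just after $I_p$. Summing \eqref{equation:step} gives
$$\sum_{m\in I_p}\ell_m^+=\frac{y\,(v_{t_1}^+-v_{t_2}^+)}{1-y^2}.$$
By Lemma \ref{lemma:window}, the coefficient of $y^d$ is $D^+=e$ for every odd $d$ with $t_1\Delta+n<d<t_2\Delta-n$. Take $d=1+\tau\Delta$, with $\tau$ as in \eqref{equation:recurrence} for a large set $F=\{m:0<|m|\le R\}$, and far from the ends of $I_p$. Since $\mu(m)-m\Delta$ is bounded, we deduce that exactly $e$ ordinary integers $m\in\bZ$ satisfy $\mu(m)=1$. The positive ones are counted by $c_1$. As $\mu$ is odd, the negative ones are counted by $c_{-1}$. Thus $c_1+c_{-1}=e=r+1$, which contradicts \eqref{equation:morse}.
\end{proof}

\begin{remark}
\label{remark:limits}
The proof of Theorem \ref{theorem:nonresonant} works because $D\le l_1$ for a non-resonant orbit. For a resonant orbit, $D$ can be larger. For example, take $n=3$ and rotation numbers $2/3$ and $-1/3$, so that $\Delta=2/3$, $\ell_1=1$ and $\ell_2=y^2$, and suppose that $\ell_3=2y+y^2$. Then $D^+=3$ and $D^-=2$, which is consistent with \eqref{equation:first} and with the bounds $l_m^{\pm}\le D^{\pm}$. Each large even degree is carried by three iterates, so Proposition \ref{proposition:lonely} does not apply. We do not know how to exclude such data.
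\end{remark}

\appendix

\section{Orientations and iteration}

We record how the data of Section \ref{subsec:local} depend on $m$. The argument is that of Gromoll--Meyer \cite{gromollmeyer}, with the signs kept. Let $g\in\bZ/m$ be rotation by $1/m$. We identify the orientation character $\sigma_m$ of $W_m$ with its value on $g$.

\begin{lemma}
\label{lemma:iteration}
\leavevmode
\begin{enumerate}
\item We have $\sigma_m=(-1)^{i_m-i_1}$. This sign is $1$ if $m$ is odd, and $(-1)^{i_2-i_1}$ if $m$ is even.
\item If $j\mid m$ and $\nu_j=\nu_m$, we may take $U_m=U_j$ and $f_m=(m/j)f_j$, with $\bZ/m$ acting through $\bZ/j$.
\item In the situation of \textup{(2)}, if $\sigma_m=\sigma_j$ then $\ell_m=y^{i_m-i_j}\ell_j$ with $i_m-i_j$ even. If $\sigma_m\ne\sigma_j$ then $\ell_m=0$.
\item If $\nu_1=0$, then $g$ fixes no nonzero vector of $U_m$. If in addition $f_m$ has a strict extremum at $0$, then $L_m(\bQ)$ lies in degrees congruent to $i_1$ modulo $2$.
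\end{enumerate}
\end{lemma}

\begin{proof}
Choose $H$ of slope greater than $m$, and $K$ divisible by $m$. For $j\mid m$, the subgroup generated by $g^j$ has order $m/j$. As in \eqref{equation:iterate}, the restriction of $a_H$ to its fixed-point set is $(m/j)\,a_{jH/m}$, and there the circle of $x^m$ becomes the circle of $x^j$. Hence the vectors of $W_m$ and $U_m$ fixed by $g^j$ form $W_j$ and $U_j$. Note also that $\dim W_j\equiv i_j+n\pmod2$.

The non-real eigenvalues of $g$ on $W_m$ occur in conjugate pairs. So
$$\sigma_m=(-1)^{\dim\ker(g+1)}=(-1)^{\dim W_m-\dim W_1}.$$
The space $\ker(g+1)$ is zero for odd $m$, and has dimension $\dim W_2-\dim W_1$ for even $m$. This proves (1).

The function $f_m$ is the restriction of $a_H$, less its critical value, to the graph of an equivariant map defined near $0\in U_m$. If $\nu_j=\nu_m$, then $g^j$ acts trivially on $U_m$. The graph then lies in the fixed-point set of $g^j$, and is the corresponding graph for $x^j$. This proves (2).

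The first claim in (3) follows from (1), (2) and \eqref{equation:Lm}. If $\sigma_m\ne\sigma_j$, then $j$ is odd and $\sigma_m=-1$. So $g^j$ acts by $-1$ on $\widetilde H^*(Z_m)\otimes\sigma_m$, and there are no invariants.

For (4), the vectors of $U_m$ fixed by $g$ form $U_1=0$. At a strict extremum, $S^{W_m}\wedge Z_m$ is the sphere of $W'=W_m$ or of $W'=W_m\oplus U_m$. If $L_m(\bQ)\ne0$, then $g$ preserves the orientation of $W'$. The vectors of $W'$ fixed by $g$ form $W_1$, so $\dim W'\equiv\dim W_1\pmod2$.
\end{proof}

\end{document}
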